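# Periodic Fatou components of polynomial diffeomorphisms of $\mathbb C^2$ with connected Julia set

Claude

*Autonomous unpublished manuscript*

## §0. Introduction.

For a polynomial in one variable, every bounded periodic Fatou component is an attracting basin, a parabolic basin or a Siegel disk. The corresponding classification for polynomial diffeomorphisms of $\mathbb C^2$ is incomplete, and the missing step concerns smooth pieces of the Julia set. Bedford and Kim [BK] proved that the forward Julia set is never a smooth manifold, and Cantat and Dujardin [CD] proved that its slices are never smooth curves. These results leave room for invariant *holomorphic* curves inside the Julia set, on which the orbits of a Fatou component might accumulate. We show that no such accumulation occurs when the Julia set is connected. This completes the classification for these maps, whatever the Jacobian.

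By [FM], a polynomial automorphism $f$ of positive entropy is conjugate to a composition of generalized Hénon maps. Let $d\ge2$ be the degree of this composition and $\delta$ its Jacobian. Let $K^\pm$ be the sets of points with bounded forward/backward orbit, and put
$$U^\pm=\mathbb C^2\setminus K^\pm,\qquad J^\pm=\partial K^\pm,\qquad K=K^+\cap K^-,\qquad J=J^+\cap J^-.$$
A periodic component $\Omega$ of ${\rm int}\,K^+$ is *recurrent* if some orbit in $\Omega$ accumulates at a point of $\Omega$. Bedford and Smillie [BS2] classified the recurrent components. When $|\delta|<1$, they are basins of sinks, of Siegel disks or of Herman rings. When $|\delta|=1$, all components are recurrent and are rotation domains. When $|\delta|>1$, there are no components.

Lyubich and Peters [LP] proved that non-recurrent periodic components are semi-parabolic basins provided that $|\delta|<d^{-2}$. This bound comes from Wiman's theorem on subharmonic functions of order less than $1/2$. Our main result needs no bound on $\delta$.

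**Theorem 1.** *Let $f$ be a polynomial automorphism of $\mathbb C^2$ of positive entropy whose Julia set $J$ is connected. Let $\Omega$ be a non-recurrent component of ${\rm int}\,K^+$ with $f^m(\Omega)=\Omega$. Then $f^{mn}$ converges on $\Omega$ to a fixed point of $f^m$ with multipliers $1$ and $\delta^m$, and $\Omega$ is a component of its semi-parabolic basin. In particular, $\Omega\cong\mathbb C^2$.*

**Corollary.** *If $|\delta|<1$ and $J$ is connected, then every periodic component of ${\rm int}\,K^+$ is an attracting basin, a semi-parabolic basin, or the basin of a Siegel disk or a Herman ring.*

Connectedness is used only through the following property. Let $\mathcal W$ be the union of the unstable manifolds of a saddle cycle, and let $\Delta$ be the unit disk. Call $f$ *tame* if the cycle can be chosen so that, for each compact $\Theta\subset U^+$, there are $\epsilon>0$ and $R<\infty$ such that every $z\in\Theta\cap\mathcal W$ is the center $E(0)$ of an injective holomorphic disk $E:\Delta\to\mathcal W$ with
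$$|E|\le R,\qquad \max_{|\zeta|\le1/2}|E(\zeta)-z|\ge\epsilon.$$
This holds, for instance, if the components of $\mathcal W\cap U^+$ are leaves of a lamination of $J^-\cap U^+$.

**Theorem 2.** *The conclusion of Theorem 1 holds for every tame $f$.*

We do not settle the classification for dissipative maps that are neither tame nor covered by [LP].

The space of limit maps, the use of its minimal subsets, and the reduction to a limit inside a strong stable manifold (Lemmas 3.1 and 3.3) are ideas of [LP]; see also [JL]. The new part replaces Wiman's theorem. We choose an invariant strip of maximal width in a strong stable manifold and follow it backward to a very long passage near a fixed point. Pieces of $\mathcal W$ leave this passage alongside the strip, and we compute in closed form where they later land. The formula contradicts tameness.

The Appendix shows that every Jacobian with $0<|\delta|<1$ occurs for a map with connected $J$. It also applies Theorem 1 to the case, discussed in [BK], where $J^+$ is a topological manifold.

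## §1. Fixed points and their invariant curves.

If $|\delta|\ge1$, then ${\rm int}\,K^+$ is empty or bounded [FM], and by Poincaré recurrence there is nothing to prove. We therefore assume $|\delta|<1$ in §§1–5.

The Green functions $G^\pm$ are continuous and plurisubharmonic. They vanish exactly on $K^\pm$, are pluriharmonic elsewhere, and satisfy $G^\pm\circ f=d^{\pm1}G^\pm$. The sets $K^-\cap\{G^+\le c\}$ are compact, and $f$ has finitely many fixed points. We use three further facts, in which $p_0$ is any saddle point.

- **(A)** A holomorphic disk on which $G^-$ is not harmonic has a transverse intersection with $W^u(p_0)$ ([BLS]; see [DL, Lemma 5.1]).
- **(B)** Since $|\delta|<1$, the set $W^s(p_0)\cap K^-$ has a compact component in the leaf topology [BS6, §5 and Corollary 7.4].
- **(C)** If $J$ is connected, then each component of $W^u(p_0)\cap U^+$ has a conformal parametrization $E_0$ by the right half-plane with $G^+(E_0(\zeta))={\rm Re}\,\zeta$ [BS6, Theorems 0.1, 0.2 and 2.1].

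**Lemma 1.1.** *If $J$ is connected, then $f$ is tame. Thus Theorem 2 implies Theorem 1.*

*Proof.* For $z=E_0(\zeta_0)\in\Theta$, put $E(\zeta)=E_0(\zeta_0+\zeta\,{\rm Re}\,\zeta_0)$. This disk lies in the compact set $K^-\cap\{G^+\le2\max_\Theta G^+\}$. Since $G^+(E(1/2))=\frac32G^+(z)$, uniform continuity of $G^+$ on that set gives $\epsilon$. □

Let $p\in J^+$ be a fixed point. Its multipliers satisfy $|\lambda_s|<1\le|\lambda_u|$. Its strong stable manifold is the image of an injective immersion $\psi^s:\mathbb C\to K^+$ with $f(\psi^s(\zeta))=\psi^s(\lambda_s\zeta)$. We take local coordinates in which $Df(p)$ is diagonal and $\psi^s(\zeta)=(0,\zeta)$, and a small bidisk $U_p=\{|x|,|y|\le r\}$.

Near $p$, the vertical cone $|dx|\le|dy|$ is preserved and expanded by $f^{-1}$. Hence the points whose backward orbits stay in $U_p$ form a $1$-Lipschitz graph through $p$ over a subset of the $x$-axis.

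Call $p$ *ordinary* if $|\lambda_u|>1$ or $\lambda_u=1$. We recall the local theory in these two cases.

*Saddles.* The coordinates can be chosen so that
$$x\circ f=\lambda_ux(1+O(y)),\qquad y\circ f=\lambda_sy(1+O(x)).\tag{1.1}$$
The unstable manifold has a parametrization $\psi^u$ that equals $(\zeta,0)$ for small $\zeta$. We put $\Lambda(\zeta)=\lambda_u\zeta$.

*Semi-parabolic points* ([U1], [U2], [Ha]; see also [BSU, §1] and [DL]). For some $\nu\ge1$ and suitable coordinates, the function $u=-1/(\nu x^\nu)$ satisfies
$$u\circ f=u+1+b/u+O(|u|^{-1-1/\nu}),\tag{1.2}$$
uniformly in $y$. Each of the $\nu$ repelling petals extends to an injective immersion $\psi^u:\mathbb C\to K^-$ such that, locally uniformly in $\zeta$,
$$u(\psi^u(\zeta-n))=\zeta-n+b\log n+{\rm const}+o(1).\tag{1.3}$$
Moreover, $\psi^u(\zeta)\in K^+$ when $|{\rm Im}\,\zeta|$ is large. We put $\Lambda(\zeta)=\zeta+1$.

In both cases $f\circ\psi^u=\psi^u\circ\Lambda$. A point whose backward orbit stays in $U_p$ is $p$ or lies on a local branch of a curve $\psi^u$. A point *of $J^+$* whose forward orbit stays in $U_p$ lies on $\{x=0\}$. The *flat metric* means $|d\zeta/\zeta|$ for a saddle and $|d\zeta|$ for a semi-parabolic point.

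Let $\mathcal T_p$ be the set of $c\ne0$ such that $\mathcal W$ crosses $\psi^s(\mathbb C)$ transversally at $\psi^s(c)$. It is invariant under multiplication by $\lambda_s$.

**Lemma 1.2.** *Let $V$ be a $\lambda_s$-invariant component of the interior of $K^s:=(\psi^s)^{-1}(K^-)$. Then $\mathcal T_p$ contains a point outside $\overline V$. It also contains two points whose ratio is not real.*

*Proof.* Since $K$ is bounded, $K^s\ne\mathbb C$. By (A), $\mathcal T_p$ accumulates at every point of $\partial K^s$. In particular it is not empty. By the inclination lemma, disks in $\psi^s(\mathbb C)$ therefore approximate any given disk in $W^s(p_0)$, where $p_0$ belongs to the cycle defining $\mathcal W$.

By (B), some Jordan curve in $W^s(p_0)\cap U^-$ surrounds a zero of $G^-$. Thus there is a Jordan curve in $\mathbb C\setminus K^s$ inside which $G^-\circ\psi^s$ violates the minimum principle. By (A), this curve surrounds a point of $\mathcal T_p$. The connected unbounded set $\overline V$ lies outside it.

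If $\mathcal T_p$ lay on a real line through $0$, so would $\partial K^s$. Then $K^s$ would be a closed half-plane equal to $\overline V$, contradicting the first assertion. □

**Lemma 1.3.** *Let $p$ be ordinary and put $g=G^+\circ\psi^u$. Every point of $\{g>0\}$ lies on a curve $\Gamma:\mathbb R\to\{g>0\}$ with $\Gamma(s+1)=\Lambda^m\Gamma(s)$ for some $m\ge1$.*

We call such a $\Gamma$ an *escaping curve*.

*Proof.* It suffices to show that $\{g>0\}$ has finitely many components, since $\Lambda$ permutes them. At a saddle, $g\circ\Lambda=d\cdot g$ shows that $g$ has finite order, so the Denjoy–Carleman–Ahlfors theorem applies. At a semi-parabolic point, choose $M$ so that $g=0$ for $|{\rm Im}\,\zeta|\ge M$. Apply the same theorem to $g(M\log w)$, extended by zero to $w\le0$. □

**Lemma 1.4.** *Let $h:Y\to K$ be holomorphic, with $Y$ connected. If $h$ factors holomorphically through $\psi^s$ on a nonempty open set, then it does so on $Y$.*

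*Proof.* By Vitali's theorem, $f^n\circ h\to p$. On a relatively compact domain meeting the given open set, $x\circ f^n\circ h$ is defined for large $n$. It vanishes on an open subset, hence identically. □

The next statement is Ushiki's theorem [Us], with repelling petals allowed.

**Lemma 1.5.** *A curve $\psi^s(\mathbb C)$ and a curve $\psi^u(\mathbb C)$, of the same or different fixed points, have no open piece in common.*

*Proof.* Otherwise, glue the two copies of $\mathbb C$ where the germs of the curves agree. By the identity theorem, the result is a Hausdorff connected Riemann surface. It maps non-constantly to $\mathbb C^2$ and contains a copy of $\mathbb C$. By uniformization it is $\mathbb C$, and each copy fills it. The two curves then coincide and lie in $K$, contrary to Liouville's theorem. □

## §2. Following a bounded disk.

Since $f$ contracts area, it contracts the normal direction to any disk whose iterates keep a definite size. We need a version that allows long intervals during which the disk is small.

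Let $M,L\ge1$. Consider a finite or infinite sequence of holomorphic disks $h_i:\Delta\to\mathbb C^2$ with
$$h_{i+1}=f^{s_i}\circ h_i,\qquad 1\le s_i\le ML,\qquad |h_i|\le M,\qquad |h_i'(0)|\ge1/M.$$
Assume that, for $t\in\Delta$,
$$|f^{s_i}(z)-h_{i+1}(t)|\le Me^L|z-h_i(t)|\quad\text{whenever}\quad|z-h_i(t)|\le e^{-L}/M.\tag{2.1}$$
Choose a unit vector $e_i$ orthogonal to $h_i'(0)$, and set
$$\Phi_i(t,v)=h_i(t)+\frac{v\,e_i}{\det(h_i'(t),e_i)}.$$
These maps have Jacobian $1$ along $v=0$. They are uniformly bi-Lipschitz charts on a bidisk $|t|,|v|\le\sigma$, where $\sigma$ depends only on $M$.

**Lemma 2.1.** *Suppose that $|t|\le\sigma/4$ and that $\eta:=Le^L|v|$ is small. Put $n_i=s_0+\dots+s_{i-1}$. Then, for all $i$,*
$$f^{n_i}(\Phi_0(t,v))=\Phi_i\big(t+O(\eta),\ \delta^{n_i}v(1+O(\eta))\big).$$
*The required smallness and the implied constants depend only on $M$ and $\delta$.*

*Proof.* By (2.1), the map $F=\Phi_{i+1}^{-1}\circ f^{s_i}\circ\Phi_i$ sends $\{|t|\le\sigma/2,\ |v|\le r_0\}$ into the $\sigma$-bidisk, where $r_0=e^{-L}/C$. It is injective and fixes $v=0$ pointwise. Its second component vanishes only on $v=0$, and the Jacobian gives $\partial_vF_2(t,0)=\delta^{s_i}$. Hence
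$$F_2=\delta^{s_i}v\,e^{\phi(t,v)},\qquad\phi(t,0)=0.$$
By the maximum principle, ${\rm Re}\,\phi\le\log(\sigma r_0^{-1}|\delta|^{-s_i})=O(L)$. The Borel–Carathéodory inequality and the Schwarz lemma now give, for $|v|\le r_0/2$,
$$|\phi|=O(Le^L|v|),\qquad|F_1-t|=O(e^L|v|).$$
For small $\eta$, it follows by induction that $|v|$ decreases at each step by at least the factor $|\delta|^{1/2}$. The errors therefore sum to $O(\eta)$. □

## §3. Limit maps and a widest strip.

Replacing $f$ by an iterate, and keeping the same $\mathcal W$, we assume that the non-recurrent component $\Omega$ is invariant. Let $\mathcal L$ be the set of limits of sequences $f^{n_k}|_\Omega$ with $n_k\to\infty$. It is compact and invariant under $h\mapsto f^{\pm1}\circ h=h\circ f^{\pm1}$. Its elements take values in $K\cap\partial\Omega\subset J^+$, and its constant elements are fixed points.

*From here until the end of §5, we suppose that $\mathcal L$ contains a non-constant map.*

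**Lemma 3.1.** *Every nonempty closed invariant subset of $\mathcal L$ contains a constant.*

*Proof.* Suppose that a minimal subset contains a non-constant $h$. Choose $z\in\Omega$ and a vector $v$ with $Dh(z)v\ne0$. Vanishing of this derivative is a closed invariant condition, so $|D(f^n\circ h)(z)v|$ is bounded below by minimality. Apply Lemma 2.1, with $s_i=L=1$, to the images of a small disk through $z$ tangent to $v$. We obtain $h(z)\in{\rm int}\,K^+$, a contradiction. □

Fix the compact closure $\Theta\subset\Omega$ of a domain $\Theta^\circ$ that meets $f(\Theta^\circ)$.

**Lemma 3.2.** *Every fixed point $p\in\mathcal L$ is ordinary.*

*Proof.* We adapt Fatou's proof of the snail lemma. Suppose that $|\lambda_u|=1$ and $\lambda_u\ne1$. If $U_p$ is small, $f^n(\Theta)$ makes arbitrarily long finite stays in $U_p$. Taking a limit at the ends of these stays gives a non-constant $h\in\mathcal L$ with $f^{-n}h(\Theta)\subset U_p$ for all $n\ge1$.

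The image under $h$ of the domain $\bigcup_{n\ge1}f^{-n}\Theta^\circ$ is a graph over a domain $Y$ in the $x$-plane. The map $f^{-1}$ induces a univalent $g:Y\to Y$ with $g(x)\sim x/\lambda_u$ as $x\to0$. By Lemma 3.1, applied to the backward limit set of $h$, some subsequence $g^{n_k}$ tends to $0$. Hence $0\notin Y$, since otherwise $g(0)=0$ and $|g'(0)|=1$.

Fix $x_0\in Y$. The functions $g^{n_k}/g^{n_k}(x_0)$ are univalent and have no zeros, so they form a normal family. A limit $\chi$ satisfies $\chi(x_0)=1$ and $\chi\circ g=\chi/\lambda_u$. It is non-constant, hence univalent. The open set $\chi(Y)$ is forward invariant under a rotation, so it contains the closure of the orbit of $1$. Thus the orbit of $x_0$ is relatively compact in $Y$, contradicting $g^{n_k}(x_0)\to0$. □

**Lemma 3.3.** *The orbit closure of any non-constant $h\in\mathcal L$ contains a non-constant map $\psi^s_p\circ\beta$, where $p\in\mathcal L$ and $\beta:\Omega\to\mathbb C$ is holomorphic.*

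*Proof.* The forward limit set of $h$ contains a fixed point $p$. Either $f^nh(\Theta)$ eventually stays in $U_p$, or it makes arbitrarily long finite stays there. In the second case, take a limit at the beginnings of these stays. In either case, the orbit closure contains a non-constant $h_1$ with $f^nh_1(\Theta)\subset U_p$ for all $n\ge0$. Since $h_1(\Theta)\subset J^+$, it lies in $\{x=0\}$. Now apply Lemma 1.4. □

If $\psi_p^s\circ\beta\in\mathcal L$ is non-constant, then $\beta(\Omega)$ lies in a $\lambda_s$-invariant component $V$ of ${\rm int}\,K^s$. Call such a component a *sector*. It is simply connected by the maximum principle. It omits $0$, since otherwise invariance would give $V=\mathbb C$.

Thus $V/\lambda_s$ is an essential annulus in the torus $\mathbb C^*/\lambda_s$. By the length–area inequality, used as in the Yoccoz inequality, the moduli of all these annuli have a finite sum. We may therefore choose a sector of maximal modulus. Let $q$ be its fixed point.

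Uniformizing this sector and composing with $\psi_q^s$ gives a map
$$H:S=\{|{\rm Im}\,t|<w_0\}\to K,\qquad H(t+1)=f(H(t)).$$
There is a holomorphic $\pi:\Omega\to S$ with $\pi\circ f=\pi+1$ and $H\circ\pi\in\mathcal L$. Let $\mathcal M$ be the closure of $\{H(\cdot+n):n\in\mathbb Z\}$. It is compact, and $F\circ\pi\in\mathcal L$ for every $F\in\mathcal M$.

**Lemma 3.4.** *Let $F\in\mathcal M$ be non-constant.*

1. *If $F=\psi\circ\beta$, where $\psi$ is a curve $\psi^s$ or $\psi^u$ of a fixed point in $\mathcal L$, then $\beta$ maps $S$ conformally onto a component of ${\rm int}\,\psi^{-1}(K)$.*
2. *The map $F$ is an immersion, and its image contains no fixed point.*

*Proof.* (1) The component $V$ containing $\beta(S)$ is simply connected and is not $\mathbb C$. It is invariant under the affine map $\psi^{-1}f\psi$, which has no fixed point in it. By Lemma 3.3, some sequence $f^{n_i}F\pi$ converges to a non-constant map into a sector $V_1$, viewed in its strong stable manifold. By Lemma 1.4, a limit of $f^{n_i}\psi|_V$ induces an equivariant holomorphic map $V\to V_1$.

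We now have equivariant maps $S\to V\to V_1$. The moduli of the quotient annuli cannot decrease along them, and the first modulus is at least the last. So all three are equal. The equality case of the Schwarz lemma shows that $\beta:S\to V$ is an isomorphism.

(2) Having a critical point at a given $t$ is a closed invariant condition on $\mathcal M$. So is taking a fixed point as value at $t$. By Lemmas 3.3 and 1.4, the orbit closure of $F$ contains a non-constant map $\psi^s\circ\beta$. By (1), this map has neither property. □

## §4. A long passage.

Fix $\varepsilon>0$ with $2\varepsilon<\log(1/|\delta|)$. Choose the bidisks $U_p$, for $p\in\mathcal L$, so small that $U_p\cup f(U_p)$ misses all the others and $\|Df\|\le|\lambda_u(p)|e^\varepsilon$ on $U_p$ in the local coordinates. Fix $t_*\in\pi(\Omega)$. Then $F(t_*+n)\in J^+$ for all $F\in\mathcal M$ and $n\in\mathbb Z$.

**Lemma 4.1.** *Given a compact $\Theta\subset S$ and a neighborhood $U$ of $p$, there is an $m$ with the following property. If $F\in\mathcal M$ and $F(t_*+n)\in U_p$ for $|n|\le m$, then $F(\Theta)\subset U$.*

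*Proof.* If $F(t_*+n)\in U_p$ for all $n$, then $F(t_*)=p$ by the local theory. Lemma 3.4 then gives $F\equiv p$. The statement follows by compactness of $\mathcal M$. □

Call an integer $n$ *free* if $H(t_*+n)$ lies in none of the bidisks. There are infinitely many negative free times. Otherwise $H(\cdot-n)$ would converge to a fixed point by Lemma 4.1, and $H$ would lie in a curve $\psi^u$, contrary to Lemma 1.5. Replacing $H$ by an integer translate, we assume that $0$ is free.

Let $n<n'\le0$ be consecutive free times. If $n'>n+1$, the intervening times are spent in a single $U_p$, and we define the *cost* of $[n,n']$ to be
$$(n'-n)(\log|\lambda_u(p)|+\varepsilon).$$
If $n'=n+1$, the cost is $\varepsilon$. By Lemma 3.1, the backward limit set of $H$ contains a constant, so the costs are unbounded.

Choose such intervals $[a_k,b_k]$ with costs $L_k\to\infty$, each more costly than all those between $b_k$ and $0$. Put $T_k=b_k-a_k$. Passing to a subsequence, we may assume that they all belong to one fixed point $p$ and that
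$$H(\cdot+a_k)\to\psi_p^s\circ\alpha,\qquad H(\cdot+b_k)\to H^u=\psi_p^u\circ\xi.$$
The limits are non-constant because $a_k$ and $b_k$ are free. They have the stated forms by Lemmas 4.1, 3.4(2) and 1.4. Write $\mu=\lambda_s(p)$, so that $\alpha(t+1)=\mu\alpha(t)$.

Using the coordinate $x$ at $p$, define for large $n$
$$\rho_n=\delta^n\,(x\circ H^u)'(-n).$$
From (1.1) or (1.3) we get
$$\frac{(x\circ H^u)'(t-n)}{(x\circ H^u)'(-n)}\to\frac{\xi'(t)}{\xi'(0)},\qquad\frac{\rho_{n+1}}{\rho_n}\to\mu.\tag{4.1}$$
Put $P_k=H^u(\cdot-b_k)\in\mathcal M$. The next proposition compares $P_k$ with a nearby piece of $\mathcal W$.

**Proposition 4.2.** *Let $c\in\mathcal T_p$ be small, let $j_k\ge0$ be integers, and put $\theta_k=\rho_{T_k+j_k}/\rho_{T_k}$. Each $t_0\in S$ lies in a disk $D$ on which there are holomorphic maps $Q_k:D\to\mathcal W$, for large $k$, with the following properties.*

1. *Both $P_k$ and $Q_k$ converge to $H$ uniformly on $D$.*
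2. *Let $x$ be the local coordinate at $q$. For any sufficiently large fixed $l$, we have $x(f^lP_k)\ne0$ for large $k$, and uniformly on $D$,*
$$\frac{x(f^lQ_k(t))}{x(f^lP_k(t))}=1-\theta_k\,\frac{c}{\alpha(t)}\,(1+o(1)).\tag{4.2}$$

*Proof.* Take a small disk $D$ about $t_0$. All estimates below are uniform for $t\in D$. By Lemma 4.1, there is an $m$ such that, for $t$ near $\overline D$, the following points lie in $\frac12U_p$:
$$H^u(t-n)\quad(n\ge m),\qquad H(t+n)\quad(a_k+m\le n\le b_k-m).$$

*Step 1: vertical disks at $p$.* Let $\Sigma_m(t)$ be the disk $\{x={\rm const},\ |y|\le r\}$ through $H^u(t-m)$. Pulling it back by the graph transform gives graphs
$$\Sigma_n(t)=\{x=g_n(y),\ |y|\le r\}$$
of slope at most $1$ through $H^u(t-n)$. They miss $\{x=0\}$, and $H^u(t-n)\to p$. By Hurwitz's theorem, $g_n\to0$ locally uniformly.

In the coordinate $y$, the maps $f:\Sigma_{n+1}\to\Sigma_n$ are uniform contractions converging to $y\mapsto\mu y$. Let $\kappa_n(t)$ be the derivative of $f^{n-m}:\Sigma_n\to\Sigma_m$ at $H^u(t-n)$. Define the *height* of a point of $\Sigma_m$ to be its $y$-coordinate minus that of $H^u(t-m)$.

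The point of $\Sigma_n$ with coordinate $y$, where $|y|\le r/2$, is sent to height $\kappa_n(t)(y+o(1))$. Indeed, for each fixed $i$, the first $i$ maps applied tend to the linear map as $n\to\infty$. The remaining maps contribute a distortion that is exponentially small in $i$.

Now apply $Df^{n-m}$ to the pair of vectors $(H^u)'(t-n)$ and $(g_n',1)$, and compare determinants. The first vector has slope at most $1$, and the second tends to $(0,1)$. With (4.1), this gives
$$\kappa_n(t)=\rho_nA(t)(1+o(1)),\tag{4.3}$$
where $A$ is holomorphic and has no zeros.

*Step 2: three points on $\Sigma_m(t)$.* The first point is $H^u(t-m)$, of height $0$. Its image under $f^{m-b_k}$ is $P_k(t)$.

The curve $H(\cdot+b_k-m)$ converges to $H^u(\cdot-m)$, so it crosses $\Sigma_m(t)$ transversally at a parameter $t_k=t+o(1)$. This is the second point. It comes from $H(t_k+a_k+m)\in\Sigma_{T_k-m}(t)$, whose $y$-coordinate tends to $\mu^m\alpha(t)$. By (4.1) and (4.3), its height is
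$$y_k=\rho_{T_k}A(t)(\alpha(t)+o(1)).$$

Finally, fix a small disk in $\mathcal W$ transverse to $\{x=0\}$ at $(0,c)$. For large $k$, it meets $\Sigma_{T_k+j_k}(t)$ in one point, which depends holomorphically on $t$. The image of this point in $\Sigma_m(t)$ is the third point. Its height is
$$y_k'=\rho_{T_k+j_k}A(t)(c+o(1)).$$
We define $Q_k(t)$ to be the image of the third point under $f^{m-b_k}$. Since $\alpha$ has no zeros,
$$y_k'/y_k=\theta_k\,(c/\alpha(t))(1+o(1)).\tag{4.4}$$
Also $|\theta_k|\le1$ for large $k$.

*Step 3: transport to time $0$.* Apply Lemma 2.1, with $L=L_k$, to the disks $H(\cdot+n)$ near $t_0$, where $n$ runs through the free times in $[b_k,0]$.

Its hypotheses hold with $M$ independent of $k$. These maps lie in a compact set of non-constant elements of $\mathcal M$, so Lemma 3.4 bounds their derivatives from below. Each time interval has cost at most $L_k$, hence length at most $L_k/\varepsilon$. By Lemma 4.1, all but boundedly many steps of an interval take place inside a single half-size bidisk. The bound on $\|Df\|$ there gives (2.1).

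Put $R_k=e^{-L_k-\varepsilon T_k}$. Then $L_ke^{L_k}R_k\to0$. Since $|\mu|=|\delta/\lambda_u(p)|$, the choice of $\varepsilon$ and (4.1) give $y_k,y_k'=o(R_k)$.

Let $z(y)\in\Sigma_m(t)$ be the point of height $y$, where $|y|\le R_k$. In the chart at time $b_k$, the point $f^m(z(y))$ has tangential coordinate $t+o(1)$. By transversality, its normal coordinate is $(C+o(1))(y-y_k)$ with $C\ne0$. After shrinking $D$, Lemma 2.1 proves (1).

In the chart at time $0$, the function $x\circ f^l$ vanishes to exactly first order along $v=0$. So Lemma 2.1 also gives
$$x\big(f^{l+m-b_k}(z(y))\big)=C_k(t)\,(y-y_k)(1+e_k(y)),$$
where $C_k(t)\ne0$ and the holomorphic functions $e_k$ tend to $0$ uniformly on $|y|\le R_k$. By Cauchy's estimate,
$$e_k(y_k')-e_k(0)=o(|y_k'|/R_k)=o(|y_k'/y_k|).$$
The ratio of the values at $y_k'$ and at $0$ is therefore $1-(y_k'/y_k)(1+o(1))$. Together with (4.4), this proves (4.2). □

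## §5. Proof of Theorem 2.

We now follow $P_k$ and $Q_k$ past $q$. For a large fixed $l$, the point $P_k(t_*+l)$ belongs to $U_q\cap J^+$ and has $x\ne0$, so its orbit leaves $U_q$. Let $N_k>l$ be the first time with $P_k(t_*+N_k)\notin U_q$. Since $P_k\to H$, we have $N_k\to\infty$.

By Lemmas 4.1 and 3.4, after passing to a subsequence,
$$f^{N_k}\circ P_k\to\psi^u\circ B.$$
Here $\psi^u$ belongs to $q$, and $B$ maps $S$ conformally onto a component $V$ of ${\rm int}\,(\psi^u)^{-1}(K^+)$, with $B(t+1)=\Lambda B(t)$. None of this depends on $c$ or $j_k$.

If $q$ is a saddle, take $j_k=0$. If $q$ is semi-parabolic, (4.1) allows us to choose $j_k$, and a subsequence, so that $-\nu N_k\theta_k\to\kappa\ne0$. Define
$$X_c=B\Big(1-\frac c\alpha\Big)\quad\text{(saddle)},\qquad X_c=B+\frac{\kappa c}\alpha\quad\text{(semi-parabolic)}.\tag{5.1}$$

**Lemma 5.1.** *On each disk $D$ of Proposition 4.2, $f^{N_k}\circ Q_k\to\psi^u\circ X_c$.*

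*Proof.* Fix large $l$ and $m$. By Lemma 4.1, $f^nP_k(D)\subset\frac12U_q$ for $l\le n\le N_k-m$. The estimates below show inductively that $f^nQ_k(D)$ stays in $U_q$ during the same times.

Suppose that $q$ is a saddle. By (1.1), step $n$ multiplies the ratio of the two $x$-coordinates by a factor whose distance from $1$ is exponentially small in $n-l$. For each fixed $n$, this factor tends to $1$ as $k\to\infty$. By (4.2), the ratio at time $N_k-m$ therefore tends to $1-c/\alpha$. The $y$-coordinates tend to $0$, and the assertion follows.

Suppose that $q$ is semi-parabolic. Put $u_n=u(f^nP_k(t))$ and $\eta_n=u(f^nQ_k(t))-u_n$. Summing (1.2) backward from time $N_k-m$ gives
$${\rm Re}\,u_n\le-(N_k-n)/2,\qquad u_l=-N_k+O(\log N_k).$$
Thus (4.2) gives $\eta_l\to\kappa c/\alpha(t)$. As long as $\eta_n$ stays bounded, (1.2) yields
$$\eta_{n+1}-\eta_n=O((N_k-n)^{-1-1/\nu}).$$
So it does stay bounded, the two orbits lie over the same repelling petal, and
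$$\eta_{N_k-i}=\kappa c/\alpha(t)+O(i^{-1/\nu})+o(1)\qquad(i\ge m).$$
By (1.3), the only possible limit of $f^{N_k}Q_k(t)$ is $\psi^u(B(t)+\kappa c/\alpha(t))$. □

Give $S$ its hyperbolic metric. For a function $\phi$ on $S$, let ${\rm osc}_t\,\phi$ be the diameter of the image of the closed hyperbolic disk of radius $\log3$ about $t$. For $B$ and $X_c$, diameters are measured in the flat metric. The following lemma is the only place where tameness is used.

**Lemma 5.2.** *For each escaping curve $\Gamma$ at $q$, there is $\epsilon_\Gamma>0$ such that $X_c(t_0)\in\Gamma$ implies ${\rm osc}_{t_0}X_c\ge\epsilon_\Gamma$.*

*Proof.* Adding a constant to $N_k$ composes $X_c$ with a power of the isometry $\Lambda$. So we may assume that $X_c(t_0)\in\Gamma([0,1])$. For large $k$, the points $f^{N_k}Q_k(t_0)$ then lie in a fixed compact subset of $U^+$. Tameness provides disks $E_k$ centered at these points, with constants $\epsilon,R$ depending only on $\Gamma$.

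The disks $f^{-N_k}\circ E_k$ lie in $K^-$, and $G^+$ tends uniformly to $0$ on them. Passing to a subsequence, we obtain
$$E_k\to E,\qquad f^{-N_k}\circ E_k\to\widehat E:\Delta\to K.$$
Since $E$ is non-constant, it omits $E(0)$ on some circle $|\zeta|=s$. If $D$ is small, the connected set $f^{N_k}Q_k(D)$ misses the image of this circle under $E_k$. It therefore lies in $E_k(s\Delta)$.

Let $\chi$ be a limit of $E_k^{-1}\circ f^{N_k}\circ Q_k$. Then $\chi(t_0)=0$, and on $D$,
$$\widehat E\circ\chi=H,\qquad E\circ\chi=\psi^u\circ X_c.$$
In particular, $\chi$ is non-constant. By Lemma 1.4, $\widehat E$ factors through $\psi_q^s$. Its image in the parameter plane is open, connected and contained in $K^s$, so it lies in the sector uniformized by $H$.

Thus $\widehat E=H\circ\tau$ for a holomorphic $\tau:\Delta\to S$ with $\tau\circ\chi={\rm id}$. By analytic continuation,
$$E=\psi^u\circ X_c\circ\tau\quad\text{on }\Delta.$$
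By the Schwarz lemma, $\tau$ maps $\{|\zeta|\le1/2\}$ into the hyperbolic disk of radius $\log3$ about $t_0$. Hence $\psi^u\circ X_c$ varies by at least $\epsilon$ on that disk. Uniform continuity of $\psi^u$ near $\Gamma([0,1])$ gives $\epsilon_\Gamma$. □

When $q$ is semi-parabolic, we need two barriers. The periodic curve $B(\mathbb R)$ divides the plane into an upper and a lower region. Neither region is contained in $(\psi^u)^{-1}(K^+)$, since $V$ would then contain a half-plane, whereas $V/\mathbb Z$ has finite modulus. By Lemma 1.3, the two regions contain escaping curves $\Gamma_+$ and $\Gamma_-$. The component of $\mathbb C\setminus(\Gamma_+\cup\Gamma_-)$ containing $V$ lies in a strip $|{\rm Im}\,\zeta|\le M_0$.

**Lemma 5.3.** *As $|{\rm Im}\,t|\to w_0$, both ${\rm osc}_t\log\alpha$ and ${\rm osc}_tB$ tend to $0$, uniformly in ${\rm Re}\,t$.*

*Proof.* By Lemma 3.4, each of $\alpha$ and $B$ embeds $S/\mathbb Z$ in a flat torus, or in a flat cylinder of finite height. Their flat derivatives are therefore square integrable on $S/\mathbb Z$. By the mean value inequality, these derivatives are $o(1/{\rm dist}(t,\partial S))$. □

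*Proof of Theorem 2.* We show that (5.1) is incompatible with Lemmas 5.2 and 5.3.

*Case 1: $q$ is a saddle.* Put $\lambda=\lambda_u(q)$. By Lemmas 3.4 and 1.2, we may choose a small $c\in\mathcal T_p$ outside $\overline{\alpha(S)}$. Then $X=X_c$ has no zeros, and
$$\frac{X'}X=\frac{B'}B+\frac c{\alpha-c}\,\frac{\alpha'}\alpha,$$
where $c/(\alpha-c)$ is bounded. Hence ${\rm osc}_tX\to0$ at the boundary of $S$.

Let $\Gamma$ be an escaping curve. By Lemma 5.2, $X^{-1}(\Gamma)$ lies in a closed substrip $S_1\subset S$. On $S_1$, we have $X\to\infty$ as ${\rm Re}\,t\to+\infty$, while $X\to0$ and $X/B\to1$ as ${\rm Re}\,t\to-\infty$. In particular, $X:S_1\to\mathbb C^*$ is proper. So the open set $\{s:\Gamma(s)\in X(S)\}$ is also closed.

If this set were all of $\mathbb R$, letting $s\to-\infty$ would give points with $X(t)\in\Gamma$ and $X(t)/B(t)\to1$. This is impossible, because periodicity keeps $\Gamma$ at positive flat distance from $V$. Thus $X(S)$ misses every escaping curve.

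By Lemma 1.3, $X(S)\subset(\psi^u)^{-1}(K^+)$. It is open and connected, and $X(-n)\in V$ for large $n$. Therefore $X(S)\subset V$, and $B^{-1}\circ X$ is a holomorphic self-map of $S$.

Let $\ell={\rm dist}_S(0,1)$ and $t_n=B^{-1}(X(n))$. The Schwarz lemma gives ${\rm dist}_S(0,t_n)\le n\ell+O(1)$, and hence ${\rm Re}\,t_n\le n+O(1)$. The function $\log|B(t)|-{\rm Re}\,t\,\log|\lambda|$ is periodic. By Lemma 5.3, for each $\eta>0$ it is at most $\eta\,{\rm dist}_S(t,\mathbb R)+C_\eta$. Consequently,
$$\log|X(n)|=\log|B(t_n)|\le n\log|\lambda|+o(n).$$
But (5.1) gives $\log|X(n)|=n\log|\lambda/\mu|+O(1)$. Since $|\mu|<1$, this is a contradiction.

*Case 2: $q$ is semi-parabolic.* By Lemma 1.2, choose small $c,c'\in\mathcal T_p$ with $c'/c\notin\mathbb R$. Put $\omega(t)=\kappa c/\alpha(t)$, and let $R>0$. By Lemmas 5.2 and 5.3, there is a horizontal line in $S$, close to the boundary, on which $X_c$ and $X_{c'}$ avoid $\Gamma_\pm$ wherever $|\omega|\le R$.

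Along this line, $\omega$ tends to $0$ at the left end and to $\infty$ at the right end. Near the left end, $X_c$ and $X_{c'}$ take values in $V$. Follow the line from there to the first point where $|\omega|=R$. Neither function has crossed the barriers, so at this point
$$|\omega|=R,\qquad|{\rm Im}\,\omega|\le2M_0,\qquad|{\rm Im}(\omega c'/c)|\le2M_0.$$
Since $c'/c$ is not real, this is impossible for large $R$.

Both cases are excluded, so $\mathcal L$ consists of constants. These are fixed points, of which there are finitely many. Hence $f^n$ converges on $\Omega$ to a single fixed point $p\in\partial\Omega$.

The two-dimensional snail lemma of [LP] states that if the iterates on a non-recurrent invariant Fatou component converge to a point, then that point has one multiplier equal to $1$ and one of modulus less than $1$. It requires no bound of the form $|\delta|<d^{-2}$. So $p$ is semi-parabolic, and $\Omega$ is a component of its basin. By [U1] and [Ha], $\Omega\cong\mathbb C^2$. This proves Theorem 2, and Theorem 1 follows by Lemma 1.1. □

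## Appendix: Two sources of connected Julia sets

Although $J^+$ is never smooth, it can be a topological $3$-manifold (see [BK]). Theorem 1 applies to all such maps.

**Proposition A.1.** *If $J^+$ is a topological $3$-manifold without boundary, then $|\delta|<1$ and $J$ is connected. Moreover, ${\rm int}\,K^+$ is a single component, of one of the types listed in the Corollary.*

*Proof.* The set $J^+$ is connected, since it is the closure of a stable manifold [BS2]. By the Jordan–Brouwer theorem, its complement has two components, each with boundary $J^+$. So ${\rm int}\,K^+$ is connected, invariant and unbounded, and $|\delta|<1$ by [FM].

Suppose that $J$ is disconnected. By [BS6], for a saddle $p$, some Jordan curve in $W^u(p)\cap U^+$ surrounds points of $J^+$. Thicken it by small transverse disks in $U^+$ and pull back. By the inclination lemma, we obtain tubes in $U^+$ that cross a fixed bidisk at $p$ and converge to $W^s_{\rm loc}(p)$. Within this bidisk, they separate $p$ from points of $J^+$ arbitrarily close to $p$. This contradicts local connectedness of $J^+$. Hence $J$ is connected, and the Corollary applies. □

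The last statement shows that connectedness places no restriction on a dissipative Jacobian.

**Proposition A.2.** *Let $0<|\delta|<1$. For large $d$, the map $f(x,y)=(y,y^d-\delta x)$ has connected Julia set.*

*Proof.* Put $\eta=(1-|\delta|)/4$. For large $d$, points of $K^-$ satisfy $|x|\le\max(1+\eta,|y|)$, and $f$ maps the bidisk $\{|x|\le1+\eta,\ |y|^d\le\eta\}$ into itself. Every orbit in $K^-\cap U^+$ therefore stays in $\{|y|^d>\eta\}$, where $d|y|^{d-1}\ge3$.

Along such an orbit, the cone $|dx|>|dy|$ is preserved and expanded by $f^{-1}$. So tangent vectors to unstable manifolds satisfy $|dx|\le|dy|$. Far along the forward orbit, $2\partial G^+=dy/y+O(|y|^{-2})$, which does not vanish on these vectors. Thus $G^+$ has no critical points on unstable manifolds in $U^+$, and $J$ is connected by [BS6, Theorems 7.3 and 0.2]. □
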